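\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parag}[theorem]{}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Integ}{\mathbb{Z}}
\newcommand{\Nat}{\mathbb{N}}
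\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\Oh}{\mathscr{O}}
\newcommand{\Gscr}{\mathscr{G}}
\newcommand{\Vscr}{\mathscr{V}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{\mathfrak{A}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\begin{document}

\title[Unipotent actions and non-rational fields of invariants]{Unipotent actions on affine space\\ and non-rational fields of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Locally nilpotent derivation, unipotent group, affine space, field of invariants, rational variety, Sarkisov program.}
\subjclass[2020]{Primary: 14R20. Secondary: 14E08, 14R10, 14E30.}

\begin{abstract}
We show that a vector group can act regularly on an affine space of characteristic zero with a non-rational field of invariants. This gives a negative answer to Bass's triangulability problem.
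\end{abstract}
\maketitle

\section*{Introduction}

Throughout, $\bk$ is an algebraically closed field of characteristic zero. A \textit{variety} is an integral separated scheme of finite type over a field. A finitely generated extension of $\bk$ is \textit{rational} if it is purely transcendental, and \textit{stably rational} if it becomes so after adjoining finitely many variables. An action of an algebraic group $G$ on $\Aff^N=\Spec\bk[x_1,\dots,x_N]$ is \textit{rationally triangulable} if one can write $\bk(x_1,\dots,x_N)=\bk(y_1,\dots,y_N)$ with each subfield $\bk(y_1,\dots,y_i)$ stable under $G$.

\medskip
In 1984, Bass \cite[Question 4]{Bass} asked whether every regular action of a unipotent group $G$ on $\Aff^N$ is rationally triangulable. By Popov \cite[Thm 3]{Popov}, and Deveney and Finston \cite{DF91} for $G=\Ga$, it is equivalent to ask whether the field $\bk(\Aff^N)^G$ is rational. This field is always stably rational. It is rational if the action is linear \cite{Miyata}, if its transcendence degree is at most $2$, or if $G=\Ga$ and $N=4$ \cite{DF94}. Popov \cite{Popov} showed that the answer becomes affirmative after adding variables. He also used the stably rational non-rational threefolds of \cite{BCSS,SB} to construct \textit{birational} actions that are not rationally triangulable, and pointed out that these leave Bass's question open. We prove:

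\begin{maintheorem}
There exist $m,N\in\Nat$ and a regular action of $\Ga^m$ on $\Aff^N$ whose field of invariants is not rational. This action is not rationally triangulable.
\end{maintheorem}

In geometric terms, some open subset of $\Aff^N$ is a cylinder $Y\times\Aff^m$ over a non-rational variety $Y$.

Section \ref{Sec:prelim} collects the known results that we use, and Section \ref{Sec:stable} gives a criterion for two affine varieties to be stably isomorphic. With this criterion we show in Section \ref{Sec:cyl} that certain stably rational fields become fields of unipotent invariants after adjoining a few variables (Thm \ref{ThmA}). The number of variables depends only on the number of divisors missed by a parametrization, and not on any dimension.

We then need stably rational fields that remain non-rational after adjoining that many variables. For one variable, examples are provided by Tschinkel and Zhang \cite{TZ} together with Gong and Xu \cite{GX}. Our construction uses $23$ variables. In Section \ref{Sec:tori} we obtain the required non-rationality for suitable quotients of tori by finite groups (Thm \ref{ThmB}). Section \ref{Sec:main} combines the two results, and the Appendix constructs the lattices that define the tori. The proof gives no explicit value of $m$ or $N$.

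\subsection*{Notations}
We write $K^{(n)}$ for the field of rational functions in $n$ variables over a field $K$. If $f$ is a function on an affine variety $V$, then $V_f=\{f\neq0\}$. Two varieties over the same field are \textit{stably isomorphic}, written $V\sim V'$, if $V\times\Aff^i\cong V'\times\Aff^j$ for some $i,j$. If $M$ is a lattice and $\kappa$ a field, then $\kappa[M]$ is the group algebra, with basis $(\chi^u)_{u\in M}$, and $\kappa(M)$ is its field of fractions. A \textit{fibration} is a projective surjective morphism with connected fibres between normal varieties.

\section{Preliminaries}\label{Sec:prelim}

Paragraph \ref{bundles} is used in Sections \ref{Sec:stable}, \ref{Sec:cyl} and \ref{Sec:main}. The rest of this section is needed only in Section \ref{Sec:tori}.

\begin{parag}\label{bundles}
By a \textit{bundle} we mean a finite composition of torsors under vector bundles. Let $V$ be a smooth variety.
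\begin{enumerate}
\item If $K_0(V)=\Integ$, the same holds for each nonempty open subset of $V$.
\item If $V'\to V$ is a bundle then $K_0(V')=K_0(V)$. If moreover $V$ is affine and $K_0(V)=\Integ$, then $V'\sim V$, because vector bundles on $V$ are stably trivial.
\item For $g_1,\dots,g_n\in\Oh(V)$, the variety $J=\{\sum g_iy_i=1\}\subseteq V\times\Aff^n$ is a bundle over $\bigcup V_{g_i}$, and $J\times\Gm\cong\{\sum g_iy_i\neq0\}\subseteq V\times\Aff^n$.
\end{enumerate}
\end{parag}

\begin{parag}\label{forms}
Let $L$ be a finitely generated extension of $\bk$. A \textit{valuation} of $L$ is always $\Rat$-valued, and either trivial or divisorial over $\bk$. It is \textit{primitive} if its value group is $\Integ$. We identify prime divisors with primitive valuations.

A \textit{form} on $L$ is a formal root $\Omega=\theta^{1/m}$ of a nonzero rational $m$-canonical form $\theta$. Its log discrepancy at a primitive valuation $v$ is $A_\Omega(v)=1+\ord_v(\theta)/m$. We extend $A_\Omega$ by homogeneity. It is then unchanged by finite extension of $L$, and $A_{f\Omega}(v)=A_\Omega(v)+v(f)$. For a nontrivial valuation $w$ of a subfield of $L$, put
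$$b_\Omega(w)=\inf\{\,A_\Omega(v)\mid v \text{ extends } w\,\}.$$

Let $E\supseteq\bk$ be a subfield which is algebraically closed in $L$, and let $\epsilon\in(0,\frac12]$ be rational. An \textit{$\epsilon$-pair over $E$} is a pair $(W,\Omega)$, where $W$ is a normal projective $E$-variety with function field $L$ and $\Omega$ is a form, such that:
\begin{itemize}
\item $-K_W$ is big, and the \textit{boundary} $\Delta=-\dv_W\Omega$ is effective;
\item $A_\Omega(v)\ge\epsilon$ for all primitive $v$ trivial on $E$.
\end{itemize}
Thus $(W,\Delta)$ is an $\epsilon$-lc log Calabi--Yau pair and $W$ is of Fano type. In particular its anticanonical ring is finitely generated. We use the minimal model program \cite{BCHM} freely.
\end{parag}

\begin{parag}\label{facts}
Fix $r$ and $\epsilon$. The numbers $t\in(0,1)\cap\Rat$, $\epsilon'>0$ and $a,q\in\Nat$ below depend only on $r$ and $\epsilon$.
\begin{enumerate}
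\item {\it Let $(W,\Omega)$ be an $\epsilon$-pair of dimension $\le r$, and let $0\le D\sim_\Rat-K_W$. Then $(W,(1-t)\Delta+tD)$ is klt. If $-K_W$ is ample, then $(W,(1+t)\Delta)$ is klt, and $|-aK_W|$ embeds $W$ with degree $\le q$ in a projective space of dimension $<q$.}

\item {\it Let $(W,\Omega)$ be an $\epsilon$-pair over $E$, let $W\to S$ be a fibration of relative dimension $\le r$, and let $w$ be a nontrivial valuation of $E(S)/E$. Then there is an $\epsilon'$-pair $(S,\Omega_S)$ with $b_\Omega(w)<A_{\Omega_S}(w)+1$.}

\item {\it Suppose that $L$ is the function field of a geometrically integral normal projective variety over $E(z)$, on which $\Omega$ has effective klt boundary. Then $\sum_x\deg(x)\,(1-b_\Omega(\ord_x))\le2$, the sum being over the closed points of $\proj^1_E$.}

\item {\it Let $\pi:Y\to X$ be a morphism of smooth projective varieties, $(Y,\Theta)$ an lc pair, $G\sim_\Rat h(K_Y+\Theta)$ an integral divisor with $h\ge1$ an integer, and $H$ a very ample divisor on $X$. Then $\pi_*\Oh(G)\otimes\Oh(lH)$ is globally generated, for some $l$ depending only on $h$ and $\dim X$.}

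\item {\it Any two birational terminal Mori fibre spaces over $\bk$ are joined by a chain of terminal Mori fibre spaces with the following property. For consecutive members $X\to S$ and $X'\to S'$ there are fibrations $S\to B\leftarrow S'$, compatible with the birational map, and a form which makes the generic fibres of both $X$ and $X'$ over $B$ into $\frac12$-pairs.}
\end{enumerate}
\end{parag}

\begin{proof}
For (a), pass to the anticanonical model, which is crepant for $\Delta$ and $D$, and apply Birkar's theorems \cite[Thms 1.1 and 1.8]{BirBAB}.

In (b) and (c), $b_\Omega$ is the log discrepancy of the generalized pair on the base given by the canonical bundle formula. Its moduli part is nef \cite{Ambro}, which gives (c). In (b), this generalized pair is $2\epsilon'$-lc with $\epsilon'$ depending only on $\epsilon$ and the relative dimension \cite[Thm 1.1]{BirFib}, and $S$ is of Fano type \cite[Lemma 2.8]{PS}. Mix in a small multiple of a big effective anticanonical $\Rat$-divisor, so that the moduli part becomes ample on a high model, and replace it by a general member of its $\Rat$-linear system. This gives $\Omega_S$.

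Statement (d) follows from Popa and Schnell \cite[Thm 1.7]{PoSch}. Statement (e) is the Sarkisov program \cite{HM}. By \cite[Def.\ 3.1 and Thm 4.28]{BLZ}, $X$ and $X'$ are birational contractions of a rank $2$ fibration over $B$. Its anticanonical divisor is big over $B$, and its $(-K)$-MMP ends with a terminal variety. A general pluri-anticanonical section on the generic fibre gives the form.
\end{proof}

\section{A criterion for stable isomorphism}\label{Sec:stable}

In this section, varieties are smooth and affine over a field $K$ of characteristic zero.

\begin{definition}
Let $X$ be a variety and $A$ a $K$-algebra. Two points $\alpha,\beta\in X(A)$ are \textit{linked} if
$$\beta=\exp(u_lD_l)\cdots\exp(u_1D_1)\,\alpha$$
for some $u_i\in A$ and some locally nilpotent derivations $D_i$ of $\Oh(X)$. This is an equivalence relation, preserved by homomorphisms $A\to A'$. An open subset $U\subseteq X$ is \textit{null} if $U(K)\neq\varnothing$ and, for every $A$, any two points of $U(A)$ are linked in $X$.
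\end{definition}

\begin{lemma}\label{hensel}
Let $x_0$ be a $K$-point of a null open subset of $X$, and let $A$ be an $s$-adically complete $K$-algebra. If $\alpha,\beta\in X(A)$ are congruent modulo $s$ and $\beta$ is linked to $x_0$, then so is $\alpha$.
\end{lemma}

\begin{proof}
Applying the same exponentials to $\alpha$ and $\beta$, we may assume that $\beta=x_0$. The generic point of $X$ is linked to $x_0$, so some morphism $\Aff^l\to X$, $u\mapsto\exp(u_lD_l)\cdots\exp(u_1D_1)x_0$, is dominant. It is therefore smooth at a $K$-point. After replacing the $D_i$ by conjugates, it is smooth at the origin. Now $\alpha$ lifts to $\Aff^l(A)$ by Hensel's lemma.
\end{proof}

\begin{definition}
Let $x_0\in X(K)$. A \textit{null degeneration} of $(X,x_0)$ consists of a variety $V$, a function $s\in\Oh(V)$ whose zero scheme $V_0$ is a smooth variety, and an isomorphism $V_s\cong X\times\Gm\times\Aff^j$ under which $s$ is the coordinate of $\Gm$. We require that the resulting $\hat A_s$-point of $X$ be linked to $x_0$, where $\hat A$ is the $s$-adic completion of $\Oh(V)$.
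\end{definition}

When $X$ is a point, the next result is close to Danielewski's fibre product construction \cite{Dan} and to Asanuma's stable structure theorem \cite{Asa}.

\begin{proposition}\label{move}
Let $V,V'$ be null degenerations of $(X,x_0)$. If $V_0\sim V_0'$ and $K_0(V')=\Integ$, then $V\sim V'$.
\end{proposition}

\begin{proof}
After multiplying $V$ and $V'$ by affine spaces, we may assume that $V_0=V_0'$ and $V_s=V'_s=\Spec R$. By smoothness, both completions can be identified with $\hat A=\Oh(V_0)[[s]]$. We get homomorphisms $\alpha,\alpha':R\to\hat A_s$ with $\Oh(V)=\alpha^{-1}(\hat A)$ and $\Oh(V')=\alpha'^{-1}(\hat A)$. As points of $\Spec R$ they are linked. Write $\alpha'=g_u\alpha$, where $u\in\hat A_s^{\,l}$ and $g_w=\exp(w_lD_l)\cdots\exp(w_1D_1)$.

Let $B=R[w_1,\dots,w_l]$. Let $\iota:R\to B$ be the inclusion and $\iota':R\to B$ the comorphism of $(x,w)\mapsto g_wx$. Then $B=\iota(R)[w]=\iota'(R)[w]$, and $\iota'(s)=s$ because $s$ is a unit. Let $\partial_i$ and $\partial_i'$ be the partial derivatives for these two presentations. Define $\beta:B\to\hat A_s$ by $\beta\iota=\alpha$ and $\beta(w)=u$, so that $\beta\iota'=\alpha'$.

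Every $K[s]$-derivation $R\to\hat A_s$ along $\alpha$ equals $d\alpha$ for a unique continuous $K[s]$-derivation $d$ of $\hat A_s$, and likewise for $\alpha'$. So $(\beta\partial_i)$ and $(\beta\partial'_i)$ are two bases of the module of $K[s]$-derivations along $\beta$, modulo those of the form $d\beta$. Hence
$$\textstyle\beta\partial_i=\sum_j\Lambda_{ji}\,\beta\partial'_j+d_i\beta\qquad\text{with }\Lambda\in\mathrm{GL}_l(\hat A_s).$$
By formal gluing \cite{BL}, the set $P$ of row vectors $c\in R^l$ with $\alpha'(c)\Lambda\in\hat A^l$ is a projective $\Oh(V')$-module of rank $l$, with $P_s=R^l$ and completion $\hat A^l\Lambda^{-1}$.

Given $n$, choose $a,a'\in R^l$ with $\alpha(a)$ and $\alpha'(a')$ sufficiently close to $u$, and put
\begin{align*}
B_n&=\iota(\Oh(V))\big[\,s^{-n}(w_i-\iota a_i) : 1\le i\le l\,\big],\\
B'_n&=\iota'(\Oh(V'))\big[\,s^{-n}\iota'(c)\cdot(w-\iota'a') : c\in P\,\big].
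\end{align*}
Then $\Spec B_n\cong V\times\Aff^l$, and $\Spec B_n'$ is a vector bundle over $V'$. By \ref{bundles}(b), it suffices to show that $B_n=B_n'$ for large $n$.

By Taylor's formula, an element $f\in B$ lies in $B_n$ if and only if $s^{n|I|}\beta(\partial^If)\in\hat A$ for all multi-indices $I$. In particular the $B_n$ increase with $n$. Since $\Oh(V')$ is finitely generated and $\alpha'(\Oh(V'))\subseteq\hat A$, we have $\iota'(\Oh(V'))\subseteq B_{n_0}$ for some $n_0$. There is then an integer $e$, independent of $n$, $a'$ and $c\in P$, such that $h=\iota'(c)\cdot(w-\iota'a')$ satisfies $s^eh\in B_{n_0}$. Let $n\ge2n_0+e$. We check the criterion for $s^{-n}h$.
\begin{itemize}
\item For $|I|\ge2$ it follows from $s^eh\in B_{n_0}$.
\item For $|I|=0$ it holds because $\beta(h)$ is as small as we wish.
\item For $|I|=1$ we have $\beta\partial_ih=(\alpha'(c)\Lambda)_i+d_i(\beta h)\in\hat A$.
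\end{itemize}
So $B_n'\subseteq B_n$. The ring $B_n'$ is described by the same criterion, with the derivatives $\partial'$ taken in the directions of the columns of $\Lambda$. The same argument therefore gives $B_n\subseteq B_n'$.
\end{proof}

\section{Cylinders in affine spaces}\label{Sec:cyl}

Let $K$ be a finitely generated extension of $\bk$. We say that a smooth affine $K$-variety $F$ is \textit{good} if it is the generic fibre of a dominant morphism $\mathscr F\to Z$ of affine $\bk$-varieties, where $\bk(Z)=K$ and some $\mathscr F\times\Aff^j$ is isomorphic to an open subset of an affine space over $\bk$. One may always shrink $Z$. So goodness passes to affine open subsets and to stably isomorphic $K$-varieties. It implies $K_0(F)=\Integ$. The main result of this section is:

\begin{theorem}\label{ThmA}
Let $g_1,\dots,g_e\in K[x_1,\dots,x_m]$ be irreducible and pairwise non-associate. Assume that $\{g_1\cdots g_e\neq0\}\subseteq\Aff^m_K$ is good, and that each field $\Frac(K[x]/(g_i))$ is stably rational over $\bk$. Then $K^{(2e+3)}$ is the field of invariants of a regular action of a vector group on an affine space over $\bk$.
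\end{theorem}

We first restore the generic points of the divisors $\{g_i=0\}$, at a cost of two variables each. What is then missing from $\Aff^m_K$ has codimension two, and three more variables suffice to deal with it.

\subsection*{Restoring a divisor}

\begin{lemma}\label{costone}
Let $U$ be a nonempty open subset of a good variety $F$, and let $F'$ be affine. If there are bundles $F'\leftarrow F''\to U$, then $F'\times\Gm$ is good.
\end{lemma}

\begin{proof}
Let $J\to U$ be as in \ref{bundles}(c), so that $J\times\Gm$ is good. The variety $J\times_UF''$ is a bundle over both $J$ and $F'$. So $J\sim F'$ by \ref{bundles}(a,b).
\end{proof}

\begin{lemma}\label{costtwo}
Let $F$ be a smooth affine $K$-variety and $g\in\Oh(F)$. If $F_g$ and the zero scheme of $g$ are good varieties, then $F\times\Gm^2$ is good.
\end{lemma}

\begin{proof}
Spread $F$ out to a smooth affine $\bk$-variety $\mathscr F$. Let $Y=\mathscr F\times\Aff^j\times\Gm$, and let $s$ be the product of $g$ and the coordinate of $\Gm$. For suitable $\mathscr F$ and $j$, there are polynomials $\eta$ and $\phi$ with
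$$\Oh(Y)_s=\bk[x_1,\dots,x_N,s^{\pm1}][1/\eta(x)]\qquad\text{and}\qquad\{s=0\}\cong\Aff^n_\phi .$$
Choose $d$ with $s^{d-1}\eta\in\Oh(Y)$. Put $B=\Oh(Y)[y]$, $w=\eta^{-1}+s^dy$ and $A=\bk[x,w,s^{\pm1}]$. Then $B_s=A_\eta$, and $\theta=\eta w$ lies in $A\cap(1+sB)$.

Let $b_1,b_2,\dots$ be finitely many generators of $B$. For large $l$, the elements
$$s,\quad(\theta-1)/s,\quad s^lx_i,\quad s^lw,\quad\theta^lb_i$$
lie in $A\cap B$. Let $V$ be the spectrum of the algebra that they generate. Then $V_s=\Spec A$, $V_\theta=\Spec B_\theta$ and $V=V_s\cup V_\theta$. So $V$ is smooth and contains $Y\times\Aff^1=\Spec B$ as an open subset. It is a null degeneration of a point, with $V_0\cong\Aff^n_\phi\times\Aff^1$.

The variety $V'=\{sy+\phi z=1\}\subseteq\Aff^{n+3}$ is a null degeneration of a point with the same special fibre. So $V\sim V'$ by Prop.\ \ref{move}. As $V'\times\Gm$ is open in an affine space, the result follows.
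\end{proof}

\subsection*{Towers}
A \textit{tower} is a sequence of $K$-varieties $X_0=\Spec K,X_1,\dots,X_m$ with
$$X_i=\{t_iy_i+\phi_iz_i=1\}\subseteq X_{i-1}\times\Aff^3,\qquad0\neq\phi_i\in\Oh(X_{i-1}).$$
The next lemma uses generic projection in the manner of \cite{BB}.

\begin{lemma}\label{tower}
If $\Sigma\subseteq\Aff^m_K$ is closed of codimension $\ge2$, there is a tower such that $X_m$ is a bundle over an open subset of $\Aff^m_K\setminus\Sigma$.
\end{lemma}

\begin{proof}
This is clear if $m\le1$. Otherwise enlarge $\Sigma$ to be reduced of pure codimension $2$. A general linear projection $\Aff^m\to\Aff^{m-1}$ maps $\Sigma$ finitely and birationally onto a reduced hypersurface $\{\phi=0\}$. This map is an isomorphism outside a closed set $\Sigma'\subseteq\Aff^{m-1}$ of codimension $\ge2$. By induction there is a bundle $X_{m-1}\to U\subseteq\Aff^{m-1}\setminus\Sigma'$.

The preimage of $\Sigma$ in $X_{m-1}\times\Aff^1$ is the graph of a function on $\{\phi=0\}$, which extends to some $b\in\Oh(X_{m-1})$. Taking $t_m=x_m-b$ and $\phi_m=\phi$, we get a bundle $X_m\to(U\times\Aff^1)\setminus\Sigma$.
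\end{proof}

\begin{definition}\label{prepared}
Let $X$ be a smooth affine $K$-variety with $K_0(X)=\Integ$, and let $\eta\in\Oh(X)$. The pair $(X,\eta)$ is \textit{prepared} if the following hold.
\begin{enumerate}
\item $X_\eta$ is null, and is isomorphic to a principal open subset of an affine space.
\item There are a morphism $a:X\to\Aff^1$, a nonempty open set $C\subseteq\Aff^1$ with $a^{-1}(C)\cong C\times\Aff^\mu$ over $C$, and a section $\sigma:\Aff^1\to X$ of $a$ which, as a point of $X(\Oh(\Aff^1))$, is linked to a $K$-point.
\end{enumerate}
\end{definition}

\begin{remark}
Condition (b) implies that $a^{-1}(C)$ is null. Indeed, write $C=\{p\neq0\}$. The partial derivatives along $\Aff^\mu$, multiplied by a high power of $p(a)$, are locally nilpotent derivations of $\Oh(X)$. They link any point $\alpha$ of $a^{-1}(C)$ to $\sigma(a(\alpha))$. If (a) also holds, then $X_\eta$ and $a^{-1}(C)$ have a $K$-point in common, and we take it as base point.
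\end{remark}

The following is the key step. It adds a storey to a tower while keeping the base of the cylinder one-dimensional.

\begin{lemma}\label{swap}
Let $(X,\eta)$ be prepared, let $\psi$ be a nonzero multiple of $\eta$, and put
$$X^+=\{ty+\vartheta\psi z=1\}\subseteq X\times\Aff^4_{t,\vartheta,y,z}.$$
Then $(X^+\times\Aff^j,\eta t)$ is prepared for some $j$.
\end{lemma}

\begin{proof}
We have $K_0(X^+)=\Integ$ by \ref{bundles}, and $X^+_t=X\times\Gm\times\Aff^2_{\vartheta,z}$. A locally nilpotent derivation of $\Oh(X_t^+)$ kills $t$, so it preserves $\Oh(X^+)$ after multiplication by a power of $t$. Hence any point of $X^+_{\eta t}$ is linked to one with $\vartheta=1$ that lies over a fixed $K$-point of $X_\psi$. The locally nilpotent derivation $\vartheta\psi\,\partial_t-y\,\partial_z$ then moves $t$ to $1$, after which $z$ can be moved to $0$. This proves \ref{prepared}(a).

It remains to find a variety $V'\sim X^+$ satisfying \ref{prepared}(b). We do this by applying Prop.\ \ref{move} twice. Write $X_\psi\cong\Aff^n_\phi$, choose $c\in C(K)$, and define
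$$V=\{\,a-c=t\tau,\ \ ty+\phi\tau z=1\,\}\subseteq X\times\Aff^n\times\Aff^4_{t,\tau,y,z},$$
where $\phi$ is a function on the factor $\Aff^n$. This variety is smooth, being a bundle over an open subset of the smooth variety $\{a-c=t\tau\}\times\Aff^n$.

\smallskip
\textit{The function $t$.} We have $V_t=X\times\Gm\times\Aff^{n+1}$. The zero schemes of $t$ on $X^+$ and on $V$ are
$$X_\psi\times\Gm\times\Aff^1\qquad\text{and}\qquad a^{-1}(c)\times\Aff^n_\phi\times\Gm\times\Aff^1,$$
which are stably isomorphic. The spectra of the two $t$-adic completions map into the null sets $X_\eta$ and $a^{-1}(C)$ respectively. So $X^+$ and $V$ are null degenerations of $X$. Hence $V\sim X^+$ and $K_0(V)=\Integ$.

\smallskip
\textit{The function $\tau$.} Rescaling $y$ and $z$, we find $V_\tau\cong X^\sharp\times\Gm$, where
$$X^\sharp=\{(a-c)y+\phi z=1\}\subseteq X\times\Aff^n\times\Aff^2 .$$
We claim that $X^\sharp$ satisfies \ref{prepared}(b) with $C^\sharp=C\setminus\{c\}$. The cylinder is obtained by solving for $y$. Choose $\xi\in\Aff^n_\phi(K)$ and put $\sigma^\sharp=(\sigma,\xi,0,1/\phi(\xi))$. A locally nilpotent derivation $D$ of $\Oh(X)$ gives the locally nilpotent derivation $\phi D-yD(a)\partial_z$ of $\Oh(X^\sharp)$. On the copy $X\times\{(\xi,0,1/\phi(\xi))\}$ of $X$ it acts as $\phi(\xi)D$. So $\sigma^\sharp$ is linked to a $K$-point, and the claim is proved.

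The zero scheme of $\tau$ on $V$ is $a^{-1}(c)\times\Aff^n\times\Gm\times\Aff^1\sim\Gm$. Let $\hat A$ be the $\tau$-adic completion of $\Oh(V)$. Then $t$ is a unit of $\hat A$ and $a=c+t\tau$. So the $\hat A_\tau$-point of $X^\sharp$ lies in the null set $a^{-1}(C^\sharp)$, and $V$ is a null degeneration of $X^\sharp$.

Now let $I$ be the ideal of the closed curve
$$\{(\sigma^\sharp(u),1/(u-c))\mid u\neq c\}\subseteq X^\sharp\times\Aff^1,$$
and let $V'=\Spec\Oh(X^\sharp\times\Aff^1)[\tau,I/\tau]$ be the deformation to its normal bundle. It is smooth, $V'_\tau=X^\sharp\times\Gm\times\Aff^1$, and its special fibre is a vector bundle over $\Gm$. The projection $V'\to X^\sharp$ is congruent to $\sigma^\sharp\circ a$ modulo $\tau$. By Lemma \ref{hensel}, $V'$ is a null degeneration of $X^\sharp$. Hence $V'\sim V\sim X^+$.

\smallskip
Over $C^\sharp$ the curve is a section of a trivial family of affine spaces, so the part of $V'$ over $C^\sharp$ is the product of $C^\sharp$ and an affine space. The section $(\sigma^\sharp,0)$, placed in the fibre $\tau=1$, is linked to a $K$-point, because the locally nilpotent derivations of $\Oh(X^\sharp)$ extend to $V'$ after multiplication by a power of $\tau$. So $V'$ satisfies \ref{prepared}(b).
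\end{proof}

\begin{proof}[Proof of Thm \ref{ThmA}]
By increasing $m$, we may assume that each $\Frac(K[x]/(g_i))$ is rational over $\bk$. Choose $h_i\in K[x]$, prime to $g_i$ and divisible by all the other $g_j$, such that $\{g_i=0,\ h_i\neq0\}$ is smooth and good. Put
$$F_i=\{g_jy_j+h_jz_j=1\text{ for }j\le i\}\subseteq\{g_{i+1}\cdots g_e\neq0\}\times\Aff^{2i}.$$
Then $F_0$ is good, $(F_i)_{g_i}\cong F_{i-1}\times\Aff^1$, and the zero scheme of $g_i$ on $F_i$ is $\{g_i=0,\ h_i\neq0\}\times\Aff^i$. By Lemma \ref{costtwo} and induction, $F_e\times\Gm^{2e}$ is good.

The variety $F_e$ is a bundle over $\Aff^m_K\setminus\Sigma$, where $\Sigma=\bigcup\{g_i=h_i=0\}$ has codimension $\ge2$. Take a tower as in Lemma \ref{tower}. Then $X_m\times\Gm^{2e+1}$ is good by Lemma \ref{costone}. Put $\psi_j=\phi_jt_1\cdots t_{j-1}$ and
$$X_i'=\{t_jy'_j+\vartheta_j\psi_jz'_j=1\text{ for }j\le i\}\subseteq X_i\times\Aff^{3i}.$$
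As $X_m'$ is a bundle over an open subset of $X_m\times\Aff^m$, Lemma \ref{costone} shows that $X_m'\times\Gm^{2e+2}$ is good.

Forgetting $y_i$ and $z_i$ makes $X_i'$ a $\Ga$-torsor over the affine variety $(X'_{i-1})^+$ formed with $\psi_i$. So $X_i'\cong(X_{i-1}')^+\times\Aff^1$. The pair $(\Aff^1,1)$ is prepared. By Lemma \ref{swap} and induction, $(X_m'\times\Aff^j,t_1\cdots t_m)$ is prepared for some $j$. Consequently $C\times\Gm^{2e+2}$ is good for some nonempty open set $C\subseteq\Aff^1_K$.

Thus there are an affine $\bk$-variety $Y$ with $\bk(Y)=K^{(2e+3)}$ and an isomorphism $Y\times\Aff^\mu\cong\Aff^N_f$. Being a unit, $f$ belongs to $\Oh(Y)$. Let $\partial_1,\dots,\partial_\mu$ be the partial derivatives along $\Aff^\mu$. For large $l$, the $f^l\partial_i$ are commuting locally nilpotent derivations of $\Oh(\Aff^N)$. They define an action of $\Ga^\mu$ whose field of invariants is $\bk(Y)$.
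\end{proof}

\section{Quotients of tori}\label{Sec:tori}

\begin{parag}\label{setting}
Let $Q$ be a finite group and $M_1$ a $Q$-lattice of even rank $\ge4$. Assume that no element $\neq1$ of $Q$ fixes a nonzero vector, and that $Q$ contains $-1$ and an element of odd order $>1$. We say that $M_1$ has \textit{width $\ge c$} if
$$\max_{\gamma\in Q}\,\langle\gamma u,n\rangle\ge c\qquad\text{for all nonzero }u\in M_1\text{ and }n\in M_1^\vee .$$
For an even integer $\ell\ge8$, put
$$\Gamma=Q\wr\Sym_\ell,\qquad M=M_1^{\,\ell},\qquad K=\bk(M)^\Gamma .$$
\end{parag}

\begin{theorem}\label{ThmB}
For every $r\in\Nat$ there exists $c$ such that $K^{(r)}$ is not rational whenever $M_1$ has width $\ge c$ and $\ell\ge c$.
\end{theorem}

We shall follow the torus along a chain of Sarkisov links. This is a form of the Noether--Fano method; combining it with the boundedness of Fano varieties is an idea of \cite{BLZ}.

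\begin{parag}\label{conventions}
Assume that $M_1$ has width $\ge c>0$. For $0\neq n\in M^\vee$, put $\|u\|_n=\max_{\gamma\in\Gamma}\langle\gamma u,n\rangle$. Then $\|u\|_n\ge c$ for all nonzero $u\in M$. So $M_\Rat$ is irreducible and $\|\ \|_n$ is a $\Gamma$-invariant norm.

Each $\gamma\neq1$ in $\Gamma$ has determinant $1$ and satisfies $\rank(\gamma-1)\ge4$. The normal closure of the alternating group $\Alt_\ell$ contains all elements $(g,g^{-1},\dots,g,g^{-1})$. So it contains $-1$, and an element $\rho$ of odd order that fixes no nonzero vector.

Let $L/K$ be a finitely generated extension with $K$ algebraically closed in $L$ and $\trdeg_KL\le r$. Then $\tilde L=L\otimes_K\bk(M)$ is a Galois extension of $L$ with group $\Gamma$. If $W$ is a normal variety with function field $L$, we write $\tilde W$ for its normalization in $\tilde L$.

A \textit{coefficient field} is a $\Gamma$-stable subfield $\kappa\supseteq\bk$ of $\tilde L$, fixed pointwise by $\Alt_\ell$, such that $\tilde L=\kappa(M)$. It is then fixed pointwise by $-1$. Given $\kappa$, choose a rational top form $\omega_\kappa\neq0$ on $\kappa^\Gamma$, and let $\omega$ be its wedge product with the logarithmic volume form of the torus. This form is $\Gamma$-invariant.

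For a valuation $v$ of $\tilde L$, define
$$\textstyle v^\flat(\sum a_u\chi^u)=\min_u v(a_u\chi^u)\quad(a_u\in\kappa),\qquad\delta(v)=A_\omega(v)-A_\omega(v^\flat).$$
Note that $A_\omega(v^\flat)=A_{\omega_\kappa}(v|_\kappa)$. We call $v$ \textit{monomial} if $v=v^\flat$; it is then determined by $w=v|_\kappa$ and the linear form $n:u\mapsto v(\chi^u)$, and we write $v=(w,n)$. The \textit{$n$-size} of $f\in\kappa(M)^*$ is the larger of the $\|\ \|_n$-diameters of the Newton polytopes of its numerator and denominator, in lowest terms.
\end{parag}

\subsection*{Valuations}

\begin{lemma}\label{delta}
Let $\kappa$ be a coefficient field and $v$ a valuation of $\tilde L$.
\begin{enumerate}
\item Let $0\neq f\in\kappa[M]$ have Newton polytope $P$, and let $\lambda>0$ be rational. If $\lambda(P-P)\cap M=\{0\}$, then $\lambda\,(v(f)-v^\flat(f))\le\delta(v)$.
\item If $v(L^*)=\Integ$, then $\delta(v)\in\Nat$, and $\delta(v)=0$ if and only if $v$ is monomial. If moreover $v$ is ramified over $L$, then $\delta(v)\ge2$.
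\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first show that the pair $(T,\lambda\dv f)$ is klt, where $T=\Spec\kappa[M]$. Let $f_\nu$ be the pullback of $f$ by the $\nu$-th power map of $T$, with $\lambda\nu\in\Nat$. This map is \'etale, so the multiplier ideal $J_\nu$ of $f_\nu^\lambda$ is the pullback of that of $f^\lambda$. In particular it is graded by $M/\nu M$.

Apply the global generation theorem for multiplier ideals \cite[Prop.\ 9.4.26]{Laz} on a fixed smooth projective toric variety on which $P$ defines a nef divisor. It shows that $J_\nu$ contains a nonzero element with exponents in $\lambda\nu P+P_0$, where the polytope $P_0$ is independent of $\nu$. For large $\nu$, no two lattice points of this set are congruent modulo $\nu M$. So $J_\nu$ contains a monomial, and the pair is klt.

This proves (a) if $v^\flat$ is trivial. Otherwise we reduce to it by inversion of adjunction \cite[Thm 5.50]{KM}.

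Suppose that $v|_\kappa$ is nontrivial. After a finite extension of $\kappa$ and a translation of $T$, we have $v(\chi^u)=0$ for all $u$. Let $U=\Spec O[M]$, where $O$ is the valuation ring of $v|_\kappa$, and let $D$ be its closed fibre. If $v|_\kappa$ is trivial, let $U=T\cup D$ be the toric variety defined by the ray of $v^\flat$.

In both cases $v$ has a centre in $D$, and $\delta(v)$ is its log discrepancy for $(U,D)$. Divide $f$ by a monomial so that $v^\flat(f)=0$. Then $D$ is a torus, and the Newton polytope of $f|_D$ lies in a translate of $P$. So $(D,\lambda\dv f|_D)$ is klt and $(U,D+\lambda\dv f)$ is lc near $D$. This is the required inequality.

(b) Both $A_\omega(v)$ and $A_{\omega_\kappa}(v|_\kappa)$ are integers, since they can be computed on $L$ and on $\kappa^\Gamma$. By (a) with $\lambda$ small, $\delta(v)\ge0$, with equality only if $v=v^\flat$.

Let $\gamma$, of order $e>1$, generate the inertia group of $v$. At the generic point of the corresponding divisor, choose a uniformizer $\pi$ with $\gamma\pi=\zeta\pi$, so that $v(\pi)=1/e$. The module of logarithmic $1$-forms has a $\gamma$-invariant basis. Hence a logarithmic form with eigenvalue $\zeta^j$, $0\le j<e$, is divisible by $\pi^j$. Apply this to an eigenbasis of the span $M\otimes\bk$ of the forms $d\log\chi^u$. The eigenvalues are stable under inversion, so the exponents $j$ add up to $\frac e2\rank(\gamma-1)$. Thus $\delta(v)\ge\frac12\rank(\gamma-1)\ge2$.
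\end{proof}

\subsection*{Standard varieties}

\begin{definition}
Let $W$ be a normal projective variety over a subfield $E$ of $L$, with function field $L$. It is \textit{vertical} if $K\subseteq E$. It is \textit{standard} if there is a coefficient field $\kappa\supseteq E$ such that each prime divisor of $\tilde W$ is monomial or is a prime divisor of $\Spec\kappa[M]$.
\end{definition}

\begin{lemma}\label{small}
Let $(W,\Omega)$ be an $\epsilon$-pair over $E$, and let $\kappa\supseteq E$ be a coefficient field. If $\Omega^m=f\omega^m$, where $f$ has $n$-size $\le\epsilon cm/4$ for some $n\neq0$, then $W$ is standard.
\end{lemma}

\begin{proof}
Let $v$ be an extension to $\tilde L$ of a prime divisor of $W$. Lemma \ref{delta}(a), applied to the denominator of $f$ with $\lambda=2/(\epsilon m)$, gives
$$1\ge A_\Omega(v)\ge A_\Omega(v^\flat)+(1-\epsilon/2)\,\delta(v).$$
As $A_\Omega(v^\flat)\ge0$, we get $\delta(v)\le1$. If $\delta(v)=0$, then $v$ is monomial. If $\delta(v)=1$, then $v$ is unramified, so $v^\flat$ has integer values. Since $A_\Omega(v^\flat)<\epsilon$, it is trivial. Then $v$ is a primitive valuation with log discrepancy $1$ over the smooth variety $\Spec\kappa[M]$, so it is a prime divisor of that variety.
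\end{proof}

\begin{lemma}\label{standard}
Let $W$ be standard over $E$, with coefficient field $\kappa$.
\begin{enumerate}
\item The map $\tilde W\to W$ is \'etale in codimension $1$, and each prime divisor of $\Spec\kappa[M]$ is a prime divisor of $\tilde W$.
\item The generic fibre of any fibration $W\to S$ over $E$ is vertical or standard.
\item Suppose that $W$ underlies an $\epsilon$-pair, and let $t$ be as in \textup{\ref{facts}}. There is a primitive $n\in M^\vee$ such that every section of $-mK_{\tilde W}$ is of the form $f\omega^{-m}$, where $f\in\kappa[M]$ and all exponents $u$ of $f$ satisfy $\|u\|_n\le m/t$.
\item Let $c\ge8/(t\epsilon)$. If $(W,\Omega)$ is an $\epsilon$-pair over $E$, and $(W',\Omega)$ is an $\epsilon$-pair over a subfield of $E$, then $W'$ is standard.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) All prime divisors of $\tilde W$ have $\delta\le1$, and $\Gamma$ fixes no divisor of the torus pointwise. With Lemma \ref{delta}(b), this gives the first claim. Let $h\in\kappa[M]$ be irreducible, and let $b\chi^u$ be one of its terms. If $\{h=0\}$ were not a divisor of $\tilde W$, then $b\chi^u/h$ would have no poles on $\tilde W$. It would be algebraic over $E$, hence in $\kappa$, which is false.

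(b) Let $E'$ be the algebraic closure of $E(S)$ in $\tilde L$. It is generated by the ratios of sections of the multiples of a divisor $H$ on $\tilde W$. Since $\kappa[M]$ is factorial, we may take $H$ supported on monomial divisors. By (a), $E'$ is then generated by elements $b\chi^u$ with $b\in\kappa$.

If $u=0$ for all of them, then $E(S)\subseteq\kappa$ and the generic fibre is standard. Otherwise, applying $-1\in\Gamma$ shows that $\chi^{2u}\in E'$ for some $u\neq0$. The orbit of $u$ spans $M_\Rat$, so $\bk(M)\subseteq E'$. Hence $K\subseteq E'\cap L=E(S)$.

(c) For $b\in\kappa^*$ and a given $m$, write $\Omega_b=b^{-1/m}\omega_\kappa$. By (a), we have $H^0(-mK_{\tilde W})=\bigoplus_uR_{m,u}\,\chi^u\omega^{-m}$. Here $R_{m,u}$ consists of $0$ and those $b\in\kappa^*$ for which
\begin{equation}\label{ineq}
A_{\Omega_b}(w)\le1+\langle u,n\rangle/m\quad\text{for each monomial prime divisor $(w,n)$ of $\tilde W$.}
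\end{equation}
If $(w,n)$ is such a divisor, so is $(w,-n)$. Hence $R_{m,u}\subseteq R_{m,0}$.

The variety $\tilde W$ is of Fano type by (a). So $R_0=\bigoplus_mR_{m,0}$ is finitely generated, being a ring of torus invariants. Put $F=\Proj R_0$. Since $-K_{\tilde W}$ is big and $R_{m,u}\subseteq R_{m,0}$, the function field of $F$ is $\kappa$. In particular $\dim F\le r$.

The inequalities \eqref{ineq} with $u=0$ present $R_0$, inside a polynomial ring in one variable over $\kappa$, as a locally finite intersection of discrete valuation rings. The essential valuations of a Krull domain occur in any such presentation. So each prime divisor of $F$ has a positive integral multiple among the $w$. Consequently $\Omega_b$ has effective boundary on $F$ for all nonzero $b\in R_{m,0}$, and $-K_F$ is big.

Let $(W,\Omega)$ be an $\epsilon$-pair, and write $\Omega^{-m}=\sum b_u\chi^u\omega^{-m}$ with $m\ge2$. For each primitive valuation $w$ of $\kappa/E$,
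$$A_{\omega_\kappa}(w)-\tfrac1m\min_uw(b_u)=A_\Omega(w,0)\ge\epsilon .$$
By Bertini's theorem, a general linear combination $b'$ of the $b_u$ gives an $\epsilon$-pair $(F,\Omega_{b'})$ over the algebraic closure of $E$ in $\kappa$.

Now let $0\neq b\in R_{m,u}$, for any $m$ and $u$, and let $(w,n)$ be as in \eqref{ineq}. By \ref{facts}(a), $(1-t)A_{\Omega_{b'}}(w)+tA_{\Omega_b}(w)\ge0$. Since $A_{\Omega_{b'}}(w)\le1$, inequality \eqref{ineq} gives $\langle u,n\rangle\ge-m/t$. The set of these $n$ is $\Gamma$-stable. It contains a nonzero element, because a nontrivial character has a pole on $\tilde W$. The primitive vector on its ray has the required property.

(d) This follows from (c) and Lemma \ref{small}.
\end{proof}

\subsection*{Fano fibrations over a standard base}

\begin{proposition}\label{lift}
Let $(W,\Omega)$ be an $\epsilon$-pair over $E$, and let $W\to S$ be a fibration whose generic fibre has ample anticanonical divisor. Suppose that $K\subseteq E(S)$ and that $S$ is standard. If $c$ and $\ell$ are large in terms of $r$ and $\epsilon$, then $W$ is standard.
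\end{proposition}

\begin{proof}
The letter $C$ denotes various numbers that depend only on $r$ and $\epsilon$. Let $t,a,q$ be as in \ref{facts}. Let $\kappa'$ be a coefficient field for $S$, let $T=\Spec\kappa'[M]$, and let $V$ be the generic fibre of $W\to S$, extended to $\kappa'(M)$. Its function field is $\tilde L$.

Call a prime divisor of $\tilde W$ \textit{interior} if it lies over a prime divisor of $T$. By Lemma \ref{standard}(a), there is one over each prime divisor of $T$, and it is unramified over $W$. So $\Omega$ does not vanish along interior divisors.

Let $n$ be given by Lemma \ref{standard}(c) for $S$ and $\epsilon'$, and write $\|\ \|=\|\ \|_n$. By that lemma and \ref{facts}(b), the monomial valuation $(0,n)$ of $\kappa'(M)$ has an extension $v$ to $\tilde L$ with $A_\Omega(v)\le C$. Let $\Vscr$ be its $\Gamma$-orbit.

Each $v\in\Vscr$ restricts to some $(0,n_v)$ with $n_v\in\Gamma n$. Choose a character $z$ with $v(z)=1$, and regard $\kappa'(M)$ as the function field of the projective $z$-line $\proj_v$ over $\kappa'(M\cap n_v^\perp)$. The points of $\proj_v\setminus\{0,\infty\}$ are prime divisors of $T$. The valuation $v$ lies over $0$, and its transform $v^-$ by $-1$ lies over $\infty$. Note that a rational function which has degree $\le d$ in $z$, for every $v\in\Vscr$, has $n$-size $\le d$.

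Put $H_j=H^0(V,-jaK_V)$. Given $u\in M_\Rat$ and $e\ge0$, say that $\sigma\in H_j$ has \textit{type $(u,e)$} if it has no pole along interior divisors and
$$v(\sigma\Omega^{ja})\ge\langle u,n_v\rangle-e\qquad\text{for all }v\in\Vscr .$$
Types add under multiplication, and $\gamma\sigma$ has type $(\gamma u,e)$.

\smallskip
\textit{Step 1. Let finitely many $\sigma_i\in H_j$ have types $(u_i,e)$, and let $v\in\Vscr$. Let $\Gscr\subseteq H_j$ be the sheaf on $\proj_v$ generated by the $z^{-\lfloor\langle u_i,n_v\rangle\rfloor}\sigma_i$. Then $\deg\Gscr\le(Cj+2e+1)\rank\Gscr$.}

We argue as Jiang does in \cite{Jiang}. A summand $\Oh(d)$ of $\Gscr$ gives a section $\sigma\neq0$, without poles along interior divisors, such that $v(\sigma\Omega^{ja})\ge d-e$ and $v^-(\sigma\Omega^{ja})\ge-e-1$. The form $\Omega'=\Omega^{1-t}\sigma^{-t/(ja)}$ has effective klt boundary on $V$, by \ref{facts}(a). The interior divisors show that $b_{\Omega'}(\ord_x)\le1$ for $x\neq0,\infty$. So \ref{facts}(c) gives
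$$0\le A_{\Omega'}(v)+A_{\Omega'}(v^-)\le C-\tfrac t{ja}(d-2e-1),$$
which bounds $d$ as required.

\smallskip
\textit{Step 2. Let $j\le q$ and $e\le C$. Let $\sigma=\sum f_i\sigma_i$ in $H_j$, where $\sigma$ has type $(u,e)$ and the $\sigma_i$ are linearly independent of types $(u_i,e)$. Then each nonzero $f_i$ lies in $\kappa'\chi^{w}$ for some $w\in M$ with $\|w+u_i-u\|\le C$.}

Apply Step 1 to $\sigma$ and the $\sigma_i$. The rank of $\Gscr$ is bounded, hence so is its degree. By Cramer's rule, $f_i\,z^{\lfloor\langle u_i,n_v\rangle\rfloor-\lfloor\langle u,n_v\rangle\rfloor}$ is a ratio of two sections of $\det\Gscr$, so it has degree $\le C$. This holds for all $v\in\Vscr$. Thus $f_i$ has $n$-size $\le C<c$, so it is a monomial. The same degree bound gives the estimate for $w$.

\smallskip
\textit{Step 3. The space $H_1$ has a basis $(\sigma_i)$ of types $(u_i,C)$.}

Fix an integer $h$ with $a/t\le h\le C$. Fix a smooth projective toric compactification $X$ of $T$, and a very ample divisor $H$ supported on $X\setminus T$. For $\nu\ge1$, let $X_\nu$ and $H_\nu$ be their copies for the lattice $\frac1\nu M$. Let $Y\to X_\nu$ be a sufficiently high smooth projective model of the field $\tilde L_\nu$ obtained from $\tilde L$ by adjoining the characters in $\frac1\nu M$.

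Take $0\neq\sigma_0\in H_1$ and put $D=\dv_Y(\sigma_0\Omega^{h+a})\sim_\Rat hK_Y$. Define an integral divisor $G$ as follows. Its vertical part over $X_\nu$ is that of $\lceil D\rceil$. Its horizontal part is the maximum of $\lceil D\rceil$ and the pullback of $\dv_V\sigma_0$. Since $(V,(1+\frac ah)\Delta)$ is klt with effective boundary, $\Theta=(G-D)/h$ has coefficients in $[0,1]$. On the generic fibre, $G$ exceeds the pullback of $\dv_V\sigma_0$ by an exceptional divisor. We may assume that $\Theta$ has simple normal crossings.

By \ref{facts}(d), $H_1\otimes\kappa'(\frac1\nu M)$ is spanned by elements $\sigma=f\sigma_0$ with $f\in H^0(Y,G+lH_\nu)$, where $l$ is independent of $\nu$. Along the divisors over interior ones we have $\lceil D\rceil\le\dv\sigma_0$, so $\sigma$ has no pole there. The poles of $\sigma\Omega^{h+a}$ are bounded by $h\Theta+lH_\nu$, and $(Y,\Theta)$ is lc. So every extension to $\tilde L_\nu$ of a valuation $v\in\Vscr$ satisfies
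$$v(\sigma\Omega^a)+hA_\Omega(v)\ge-l\,v(H_\nu).$$
The right side tends to $0$ as $\nu\to\infty$. For large $\nu$ we therefore have $v(\sigma\Omega^a)\ge-C$.

These conditions on $\sigma$ are preserved by $\bk$-linear combinations and by the Galois group of $\tilde L_\nu/\tilde L$. So they hold for the eigencomponents of $\sigma$. Such a component is $\chi^{-u}\sigma'$ with $u\in\frac1\nu M$ and $\sigma'\in H_1$, and $\sigma'$ has type $(u,C)$. These elements $\sigma'$ span $H_1$.

\smallskip
\textit{Step 4. The variety $V$ is defined over $\kappa'$.}

Apply Step 2 to $\gamma\sigma_1$, for all $\gamma\in\Gamma$. It shows that the orbit of $u_1$ in $M_\Rat/M$ is covered by at most $q$ balls of radius $C$. Join two points of the orbit if their distance is at most twice this radius. The resulting graph has at most $q$ components, each of bounded diameter. As $\ell>q$, the group $\Alt_\ell$ preserves every component, and hence so do $-1$ and $\rho$.

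Using $-1$, we see that $u_1$ is within $C$ of some $y\in\frac12M$. Then $\rho y-y$ lies in $\frac12M$ and is within $C$ of $M$. As $c$ is large, it lies in $M$. Since the powers of $\rho$ add up to zero, an odd multiple of $y$ lies in $M$. So $y\in M$.

The same applies to every $u_i$. After multiplying the $\sigma_i$ by characters, we may therefore assume that they all have type $(0,C)$. Step 2 now has two consequences.
\begin{itemize}
\item The relations of degree $\le q$ among the $\sigma_i$ are spanned by relations with coefficients in $\kappa'$. They cut out $V$ as a set. So $V=V_0\times_{\kappa'}\kappa'(M)$ for a projective $\kappa'$-variety $V_0$ with homogeneous coordinates $\sigma_i$.
\item The $\kappa'$-span of the $\sigma_i$ is $\Gamma$-stable. The group $\Alt_\ell$ acts on it $\kappa'$-linearly, hence trivially, because $q<\ell-1$.
\end{itemize}
So $\kappa=\kappa'(V_0)$ is a coefficient field for $L$, and it contains $E$.

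\smallskip
\textit{Step 5. The size of $\Omega$.}

We may assume that $\sigma_1$ is general in the $\kappa'$-span of the $\sigma_i$. The divisor of $\sigma_1\omega^a$ on $V$ comes from $V_0$, so $\sigma_1=gb\,\omega^{-a}$ with $g\in\kappa'(M)$ and $b\in\kappa$. The form $\Omega_1=\sigma_1^{-1/a}$ defines a constant family of lc pairs over $\proj_v$. Hence $b_{\Omega_1}(\ord_x)$ equals $1-\ord_x(g)/a$ for $x\neq0,\infty$, and $-\ord_x(g)/a$ for $x=0,\infty$. The interior divisors bound the first number by $1$, and $v,v^-$ bound the second by $C$. So $g$ has degree $\le C$ on $\proj_v$.

Let $R_j$ be the $\kappa'$-span of the monomials of degree $j$ in the $\sigma_i$, with $j$ large and divisible. Then $\tau=\Omega^{-ja}$ is an element of $H_j=R_j\otimes\kappa'(M)$ of type $(0,0)$. Let $d$ be the degree of its polar divisor as an $R_j$-valued function on $\proj_v$. Let $\Gscr$ be the sheaf generated by $R_{2j}$ and $\tau R_j$.

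At each pole, multiplication by the leading coefficient of $\tau$ is injective, because $V_0$ is geometrically integral. So $\deg\Gscr\ge d\dim R_j$. Step 1 gives $\deg\Gscr\le Cj\dim R_{2j}$. Since $\dim R_{2j}\le2^{r+1}\dim R_j$ for large $j$, we get $d\le Cj$.

It follows that $(\omega/\Omega)^{ja}=(\tau/\sigma_1^j)(gb)^j\in\kappa(M)$ has $n$-size $\le Cj$. By Lemma \ref{small}, $W$ is standard.
\end{proof}

\begin{proposition}\label{dichotomy}
Suppose that $L/K$ is geometrically unirational of transcendence degree $\le r$. If $c$ and $\ell$ are large in terms of $r$ and $\epsilon$, then every $\epsilon$-pair with function field $L$ is vertical or standard.
\end{proposition}

\begin{proof}
We use induction on $r$, for all $\epsilon$ at once. We first prove:
\begin{enumerate}
\item[$(*)$] \it Let $(W,\Omega)$ be an $\epsilon$-pair over $E$ with function field $L$. Let $W\to S$ be a fibration whose generic fibre $V$ has positive dimension and ample anticanonical divisor. If $V$ is vertical or standard, then $W$ is vertical or standard.
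\end{enumerate}
If $V$ is standard, apply Lemma \ref{standard}(d). Suppose that $V$ is vertical and $W$ is not. Then $S$ underlies an $\epsilon'$-pair by \ref{facts}(b), so it is standard by the induction hypothesis. Now apply Prop.\ \ref{lift}. This proves $(*)$.

Next we show that \textit{some} terminal Mori fibre space over $\bk$ with function field $L$ has vertical or standard generic fibre. If $L\neq K$, run the minimal model program over a projective model of $K$. If $L=K$, let $X$ be a smooth projective toric compactification of $\Spec\bk[M]$ on which $\Gamma$ acts. The quotient $X/\Gamma$ is standard, uniruled and $\Rat$-factorial, and it is terminal by Lemma \ref{delta}(b). The minimal model program takes it to a Mori fibre space with standard total space, and Lemma \ref{standard}(b) applies.

It follows that \textit{every} terminal Mori fibre space with function field $L$ has this property. Indeed, consider one step of a chain as in \ref{facts}(e), and suppose that the generic fibre of $X\to S$ is vertical or standard. Then so is that of $X\to B$, by $(*)$; so is that of $X'\to B$, by Lemma \ref{standard}(d); and so is that of $X'\to S'$, by Lemma \ref{standard}(b).

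Finally, let $(W,\Omega)$ be any $\epsilon$-pair of positive dimension over $E$. Spread $W$ out over a projective model $B$ of $E$, take a $\Rat$-factorial terminal modification, and run the minimal model program over $B$. On the generic fibre over $B$, the boundary of $\Omega$ stays effective and $-K$ stays big; for the terminal modification this is the negativity lemma. We reach a Mori fibre space $X\to S$ over $B$ such that $(X_E,\Omega)$ is an $\epsilon$-pair. By $(*)$, $X_E$ is vertical or standard. By Lemma \ref{standard}(d), so is $W$.
\end{proof}

\begin{proof}[Proof of Thm \ref{ThmB}]
Suppose that $L=K^{(r)}$ is the function field of a projective space over $\bk$. This space underlies a $\frac12$-pair and is not vertical, so it is standard by Prop.\ \ref{dichotomy}. By Lemma \ref{standard}(a), it has a connected cover with group $\Gamma$ which is \'etale in codimension $1$. This is impossible, by purity of the branch locus and because projective space is simply connected.
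\end{proof}

\section{Bass's problem}\label{Sec:main}

\begin{parag}\label{quaternion}
Let $p$ be an odd prime and $\zeta$ a primitive $4p$-th root of unity. Consider the ring
$$\Lambda=\Integ[\zeta]\oplus\Integ[\zeta]j,\qquad j^2=-1,\quad j\zeta=\zeta^{-1}j .$$
It is an order in a totally definite quaternion algebra over $\Rat(\zeta+\zeta^{-1})$. The units $\zeta$ and $j$ generate the binary dihedral group $Q$ of order $8p$, and $\Lambda$ is a quotient of $\Integ Q$. Every nonzero left ideal $M_1$ of $\Lambda$ satisfies the assumptions of \ref{setting}. We call it \textit{stably free} if $M_1\oplus\Lambda\cong\Lambda^2$.
\end{parag}

\begin{proposition}\label{param}
If $M_1$ is stably free, then the field $K$ of \textup{\ref{setting}} satisfies the hypotheses of Thm \ref{ThmA} with $e=10$.
\end{proposition}

\begin{proof}
We use permutation resolutions, as in \cite{EM}. The lattice $\Lambda$ is induced from the lattice $\Integ[\zeta^2]$ of the subgroup $\langle\zeta^2\rangle=C_2\times C_p$. There is an exact sequence
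$$0\to\Integ[\zeta^2]\to\Integ[C_2\times C_p]\to\Integ[C_2]\oplus\Integ[C_p]\to\Integ\to0,$$
in which the last map splits because $p$ is odd. So there is an exact sequence $0\to\Lambda\to P_1\to P_2\to0$, where $P_1$ and $P_2$ are permutation $Q$-lattices with two orbits each.

Form the pushout of the two embeddings of $M_1\oplus\Lambda\cong\Lambda^2$, into $M_1\oplus P_1$ and into $P_1^2$. Since extensions of permutation lattices split, we get an exact sequence
$$0\to M_1\to P\to P'\to0,\qquad P=P_1^2\oplus P_2,\quad P'=P_1\oplus P_2^2 .$$
Write $T_1,T_P,T_{P'}$ for the corresponding tori. Then $T_P\to T_1$ is an equivariant $T_{P'}$-torsor, and $T_{P'}$ is the complement of six orbits of hyperplanes in a representation of $Q$.

Embed $Q$ in $\mathrm{SL}_2(\bk)$. Let $U\subseteq\Aff^2$ be the complement of the three orbits of lines whose stabilizer is larger than $\pm1$. Then $Q$ acts freely on $U$, and $U/Q\cong(\Aff^1\setminus\{0,1\})\times\Gm$. The variety $(U\times T_P)/Q$ is open in a vector bundle over $U/Q$. So its product with some affine space is open in an affine space.

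Let $D\subseteq\Aff^\ell$ be the complement of the diagonals, and put
$$\mathscr F=\big((U\times T_P)^\ell\times D\big)/\Gamma .$$
Lagrange interpolation gives $((\Aff^n)^\ell\times D)/\Sym_\ell\cong\Aff^{n\ell}\times D/\Sym_\ell$, and $D/\Sym_\ell$ is open in $\Aff^\ell$. Hence some $\mathscr F\times\Aff^j$ is open in an affine space. That is, the generic fibre $F$ of $\mathscr F\to T_1^\ell/\Gamma$ is good.

By Hilbert's Theorem 90, the torsor above becomes trivial over the generic point of $T_1^\ell/\Gamma$. So $F$ is the twist of $(U\times T_{P'})^\ell\times D$ by $\bk(M)/K$. The latter variety is the complement of $3+6+1$ orbits of hyperplanes in a representation of $\Gamma$. By Hilbert's Theorem 90 again, $F=\{g_1\cdots g_{10}\neq0\}\subseteq\Aff^m_K$ with the $g_i$ irreducible. Moreover $\Frac(K[x]/(g_i))$ is purely transcendental over $\bk(M)^H$, where $H$ is the stabilizer of a hyperplane in the $i$-th orbit.

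The group $H$ is either $H_1\times(Q\wr\Sym_{\ell-1})$ with $H_1\subseteq Q$, or $(Q\wr\Sym_2)\times(Q\wr\Sym_{\ell-2})$. The construction just given shows that $T_1^i/(Q\wr\Sym_i)$ is stably rational for every $i$. Also $T_1/H_1$ is stably birational to $(U\times T_P)/H_1$, hence to the rational surface $U/H_1$. So $\bk(M)^H$ is stably rational in both cases.
\end{proof}

\begin{theorem}\label{main}
There is a regular action of a vector group on an affine space over $\bk$ whose field of invariants is not rational. It is not rationally triangulable.
\end{theorem}

\begin{proof}
Let $c$ be given by Thm \ref{ThmB} for $r=23$. By Lemma \ref{lattice}, for large $p$ there is a stably free left ideal $M_1\subseteq\Lambda$ of width $\ge c$. Choose an even $\ell\ge\max(c,8)$, and let $K$ be as in \ref{setting}. By Prop.\ \ref{param} and Thm \ref{ThmA}, $K^{(23)}$ is the field of invariants of a regular action of a vector group on an affine space. By Thm \ref{ThmB}, it is not rational. The last assertion follows from \cite[Thm 3]{Popov}: a rationally triangulable action of a connected solvable group has a rational field of invariants.
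\end{proof}

\section{Appendix}

Stably free modules over quaternionic group rings that are not free were discovered by Swan \cite{Swan}. We need some that have large width, and we find them by counting.

\begin{lemma}\label{lattice}
Let $c\in\Nat$. For all sufficiently large primes $p$, the ring $\Lambda$ of \textup{\ref{quaternion}} has a stably free left ideal of width $\ge c$.
\end{lemma}

\begin{proof}
Let $F=\Rat(\zeta+\zeta^{-1})$, with ring of integers $O$ and degree $d=p-1$. It is a quadratic extension of the real subfield of the $p$-th cyclotomic field, so its discriminant is at least $p^{d-2}$. Since $\zeta-\zeta^{-1}$ is a unit, $\Lambda$ is an Azumaya $O$-algebra. In particular it is a maximal order, unramified at all finite places.

By Eichler's theorem \cite[\S\S34--35]{Reiner}, a left ideal is stably free if its reduced norm is trivial in the narrow class group of $F$. Give each ideal class the weight $[\Lambda'^*:O^*]^{-1}\le1$, where $\Lambda'$ is its right order. By Eichler's mass formula, the total weight is $2^{1-d}|\zeta_F(-1)|\,h_F$, and it is shared equally among the narrow classes \cite{Vig,SV}. There are at most $2^dh_F$ narrow classes. By the functional equation of $\zeta_F$, the number of isomorphism classes of stably free left ideals is at least
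\begin{equation}\label{mass}
2^{1-2d}\,|\zeta_F(-1)|\ \ge\ (8\pi^2)^{-d}\,p^{3(d-2)/2}.
\end{equation}

Now let $M_1$ be a nonzero left ideal that does not have width $\ge c$. There are nonzero $u\in M_1$ and $n\in M_1^\vee$ with $|\langle\gamma u,n\rangle|<c$ for all $\gamma\in Q$. The map $x\mapsto\sum_\gamma\langle\gamma^{-1}x,n\rangle\gamma$ embeds $M_1$ equivariantly in $\Integ Q$, inside the simple factor $\Lambda\otimes\Rat$ of $\Rat Q$. Composing with $\Integ Q\to\Lambda$, we may assume that
$$\Lambda\xi\subseteq M_1\subseteq\Lambda,$$
where $\xi\neq0$ is an integral combination of the elements of $Q$ with coefficients of absolute value $<c$. There are at most $(2c)^{8p}$ such $\xi$. Each has absolute value $\le8pc$ at every real place, so $[\Lambda:\Lambda\xi]\le(8pc)^{4d}$.

By Morita equivalence at each prime, the left ideals containing $\Lambda\xi$ correspond to the submodules of an $O$-module
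$$\textstyle G=\bigoplus_{\mathfrak p}\big(O/\mathfrak p^{a_{\mathfrak p}}\oplus O/\mathfrak p^{b_{\mathfrak p}}\big),\qquad|G|=[\Lambda:\Lambda\xi]^{1/2}.$$
A submodule of $O/\mathfrak p^a\oplus O/\mathfrak p^b$ is determined by its projection to the first summand, its intersection with the second, and a homomorphism between two cyclic modules. So there are at most $(a+1)(b+1)\,\mathrm N\mathfrak p^{(a+b)/2}$ of them.

The ratio $(a+1)/\mathrm N\mathfrak p^{a/8}$ is bounded by an absolute constant. It is at most $1$ when $\mathrm N\mathfrak p\ge256$, and at most $256d$ primes have smaller norm. Hence $G$ has at most $C_0^{\,d}|G|^{5/8}$ submodules, with $C_0$ absolute. So the ideals that do not have width $\ge c$ fall into at most
$$(2c)^{8p}\,C_0^{\,d}\,(8pc)^{5d/4}$$
isomorphism classes. Since $\frac54<\frac32$, this is smaller than \eqref{mass} for large $p$.
\end{proof}

\begin{thebibliography}{BCHM10}

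\bibitem[Amb04]{Ambro}
F.~Ambro. Shokurov's boundary property. {\em J. Differential Geom.}, 67:229--255, 2004.

\bibitem[Asa87]{Asa}
T.~Asanuma. Polynomial fibre rings of algebras over Noetherian rings. {\em Invent. Math.}, 87:101--127, 1987.

\bibitem[Bas84]{Bass}
H.~Bass. A non-triangular action of $\Ga$ on $\Aff^3$. {\em J. Pure Appl. Algebra}, 33:1--5, 1984.

\bibitem[BB14]{BB}
F.~Bogomolov and C.~B\"ohning. On uniformly rational varieties. In {\em Topology, geometry, integrable systems, and mathematical physics}. Amer. Math. Soc., 2014.

\bibitem[BCHM10]{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem[BCSS85]{BCSS}
A.~Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P.~Swinnerton-Dyer. Vari\'et\'es stablement rationnelles non rationnelles. {\em Ann. of Math.}, 121:283--318, 1985.

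\bibitem[Bir21]{BirBAB}
C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. {\em Ann. of Math.}, 193:347--405, 2021.

\bibitem[Bir23]{BirFib}
C.~Birkar. Singularities on Fano fibrations and beyond. arXiv:2305.18770.

\bibitem[BL95]{BL}
A.~Beauville and Y.~Laszlo. Un lemme de descente. {\em C. R. Acad. Sci. Paris}, 320:335--340, 1995.

\bibitem[BLZ21]{BLZ}
J.~Blanc, S.~Lamy, and S.~Zimmermann. Quotients of higher-dimensional Cremona groups. {\em Acta Math.}, 226:211--318, 2021.

\bibitem[Dan89]{Dan}
W.~Danielewski. On a cancellation problem and automorphism groups of affine algebraic varieties. Preprint, Warsaw, 1989.

\bibitem[DF91]{DF91}
J.~K. Deveney and D.~R. Finston. Rationally triangulable automorphisms. {\em J. Pure Appl. Algebra}, 72:1--4, 1991.

\bibitem[DF94]{DF94}
J.~K. Deveney and D.~R. Finston. Fields of $G_a$ invariants are ruled. {\em Canad. Math. Bull.}, 37:37--41, 1994.

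\bibitem[EM73]{EM}
S.~Endo and T.~Miyata. Invariants of finite abelian groups. {\em J. Math. Soc. Japan}, 25:7--26, 1973.

\bibitem[GX26]{GX}
T.~Gong and S.~Xu. Irrationality of the first stabilization of a complex smooth cubic threefold. arXiv:2609.21642.

\bibitem[HM13]{HM}
C.~Hacon and J.~McKernan. The Sarkisov program. {\em J. Algebraic Geom.}, 22:389--405, 2013.

\bibitem[Jia18]{Jiang}
C.~Jiang. On birational boundedness of Fano fibrations. {\em Amer. J. Math.}, 140:1253--1276, 2018.

\bibitem[KM98]{KM}
J.~Koll\'ar and S.~Mori. {\em Birational geometry of algebraic varieties}. Cambridge Univ. Press, 1998.

\bibitem[Laz04]{Laz}
R.~Lazarsfeld. {\em Positivity in algebraic geometry II}. Springer, 2004.

\bibitem[Miy71]{Miyata}
T.~Miyata. Invariants of certain groups I. {\em Nagoya Math. J.}, 41:69--73, 1971.

\bibitem[Pop15]{Popov}
V.~L. Popov. Bass' triangulability problem. arXiv:1504.03867.

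\bibitem[PS09]{PS}
Yu.~G. Prokhorov and V.~V. Shokurov. Towards the second main theorem on complements. {\em J. Algebraic Geom.}, 18:151--199, 2009.

\bibitem[PS14]{PoSch}
M.~Popa and C.~Schnell. On direct images of pluricanonical bundles. {\em Algebra Number Theory}, 8:2273--2295, 2014.

\bibitem[Rei75]{Reiner}
I.~Reiner. {\em Maximal orders}. Academic Press, 1975.

\bibitem[SB04]{SB}
N.~I. Shepherd-Barron. Stably rational irrational varieties. In {\em The Fano Conference}, pages 693--700. Univ. Torino, 2004.

\bibitem[SV19]{SV}
D.~Smertnig and J.~Voight. Definite orders with locally free cancellation. {\em Trans. London Math. Soc.}, 6:53--86, 2019.

\bibitem[Swa62]{Swan}
R.~G. Swan. Projective modules over group rings and maximal orders. {\em Ann. of Math.}, 76:55--61, 1962.

\bibitem[TZ26]{TZ}
Yu.~Tschinkel and Z.~Zhang. Universal torsors over quartic del Pezzo surfaces and stable rationality. arXiv:2608.20029.

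\bibitem[Vig76]{Vig}
M.-F. Vign\'eras. Simplification pour les ordres des corps de quaternions totalement d\'efinis. {\em J. Reine Angew. Math.}, 286/287:257--277, 1976.

\end{thebibliography}

\end{document}
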